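# Bridgeland semistability is always open, but not always bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every numerical Bridgeland stability condition on a smooth and proper category over an algebraically closed field, we prove that semistability is open in families. Hence the semistable objects form an algebraic stack. When there are no strictly semistable objects, the moduli space is separated and its irreducible components are proper. However, there can be infinitely many components. We give an example on a ruled surface, which disproves the boundedness conjecture of Halpern-Leistner and Robotis.

## 1. Introduction

Let $k$ be an algebraically closed field. Let $\mathcal T$ be a smooth and proper dg category over $k$, for example $D^b(X)$ for a smooth projective variety $X$, or an admissible subcategory of it. Let $\sigma=(Z,\mathcal P)$ be a numerical stability condition, with the support property with respect to a homomorphism $v\colon K_0(\mathcal T)\to\Lambda$ to a lattice. Write $\mathcal M_\sigma(w,\phi)$ for the stack of semistable objects of class $w\neq0$ and phase $\phi$.

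Is $\mathcal M_\sigma(w,\phi)$ always algebraic? If so, does it always have a proper good moduli space? Both questions are recorded as open in [LLL, §1.1].

### Previous results

The questions reduce to *openness* and *boundedness* of semistability.

- Abramovich and Polishchuk posed the *generic flatness problem* [AP, Problem 3.5.1]: does a family in the constant extension of a noetherian heart have its fibres in that heart over a nonempty open set? They obtained a dense set of such fibres.
- Toda [T] deduced openness from generic flatness together with boundedness, and treated K3 surfaces. Piyaratne and Toda [PT] treated the tilting construction on threefolds.
- Openness and boundedness are imposed as additional axioms in [BLM] and [BM, Definition 2.1]. In characteristic zero they give proper good moduli spaces [AHH].
- Halpern-Leistner and Robotis [HR] deduced both properties from a *mass–Hom bound*: for each $G$ there is a constant $c_G$ with $\dim\operatorname{Hom}(G,E)\le c_G\,m_\sigma(E)$ for all $E$. They conjectured that every stability condition on a smooth and proper category has such a bound [HR, Conjecture 1].
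- Li, Liu, Liu, Macrì, Perry, Stellari and Zhao [LLL] proved the bound, and constructed proper moduli spaces, for a distinguished component of the stability manifold of any projective scheme.

### New results

The first theorem needs no boundedness assumption and no information about how $\sigma$ was constructed.

**Theorem A.** *Let $\mathcal T$ be proper over $k$ and let $\sigma$ be a numerical stability condition.*

1. *For each field $L\supset k$ there is a unique slicing $\mathcal P_L$ of $\mathcal T_L$ such that base change sends $\mathcal P(\phi)$ into $\mathcal P_L(\phi)$ for all $\phi$. An object $E$ lies in $\mathcal P_L(\phi)$ if and only if*
$$\operatorname{Hom}(A_L,E)=0=\operatorname{Hom}(E,B_L)\quad\text{for all }A\in\mathcal P(>\phi),\ B\in\mathcal P(<\phi).$$
2. *For a family $E$ over a finite type $k$-scheme, the base has a finite stratification such that, on each stratum, $E$ has a filtration inducing the Harder–Narasimhan (HN) filtration of every fibre.*
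3. *For a family $E$ over any $k$-scheme $S$ and any interval $I\subset\mathbb R$, the set $\{x\in S: E_x\in\mathcal P_{\kappa(x)}(I)\}$ is open.*
4. *If $\mathcal T$ is also smooth, then $\mathcal M_\sigma(w,\phi)$ is an algebraic stack locally of finite type over $k$.*

Existence of base change in (1) is known in the geometric setting [BLM], and uniqueness shows that ours agrees with it. Taking $I=(\phi,\phi+1]$ in (3) solves the generic flatness problem for all hearts of numerical stability conditions.

**Theorem B.** *Let $\mathcal T$ be smooth and proper. Suppose every object of $\mathcal P(\phi)$ of class $w$ is stable. Then $\mathcal M_\sigma(w,\phi)$ is a $\mathbb G_m$-gerbe over a separated algebraic space, locally of finite type over $k$, whose irreducible components are proper.*

The whole space need not be proper.

**Theorem C.** *There are a smooth complex projective surface $X$, a numerical stability condition $\sigma$ on $D^b(X)$ with the support property for a rank two lattice, and a class $w$ as in Theorem B, such that $\mathcal M_\sigma(w,1)$ has infinitely many connected components. Moreover:*

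1. *$\dim\operatorname{Hom}(\mathcal O_X,E)$ is unbounded on the stable objects $E$ of mass $1$;*
2. *there is an unbounded set of semistable objects with the same phase and the same Chern character.*

So the first question has a positive answer, the second has a negative answer, and [HR, Conjecture 1] is false. The conjecture and the questions allow any lattice $\Lambda$. We do not decide boundedness under the stronger assumption of support on the full numerical Grothendieck group, which by [C] is necessary for a mass–Hom bound.

### Method

We start from the idea of Saorín [S]: study a t-structure on small objects inside the unbounded category, and identify the small objects of the large heart with its finitely presented objects. Saorín deduces coherence of the large heart from the fact that the t-structure restricts. In §3 we use this identification in the other direction, over a polynomial ring. The resulting t-structure is essentially known [AP, P, AGH]. It controls the fibres of one truncation over an open set, but those of the other only over a dense set.

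The new step, in §4, is to apply the construction to both $\mathcal T$ and $\mathcal T^{op}$, at slightly different phases. The two dense sets meet, and one common point is enough to control both truncations over an open set.

## 2. Conventions

Categories such as $\mathcal T$ are small, idempotent complete, pretriangulated dg categories over $k$. For a commutative $k$-algebra $R$, let $\widehat{\mathcal T}_R$ be the category of $R$-modules in $\widehat{\mathcal T}=\operatorname{Ind}\mathcal T$. Its subcategory $\mathcal T_R$ of compact objects is the thick closure of the objects $F_R=F\otimes R$ with $F\in\mathcal T$. Objects of $\mathcal T_R$ are *families* over $\operatorname{Spec}R$, and fibres are derived. For $\mathcal T=D^b(X)$ with $X$ smooth and proper, $\mathcal T_R=\operatorname{Perf}(X_R)$.

We use the following standard facts; see [TV].

- **(F1)** The formation of $\mathcal T_R$ commutes with filtered colimits of rings. Thus objects, morphisms and triangles spread out.
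- **(F2)** $(\mathcal T^{op})_R\simeq(\mathcal T_R)^{op}$, compatibly with base change.
- **(F3)** If $\mathcal T$ is proper and $E,F\in\mathcal T_R$, then $\operatorname{RHom}(E,F)$ is perfect over $R$ and commutes with base change. So $\dim\operatorname{Hom}(E_x,F_x)$ is upper semicontinuous and $\chi(E_x,F_x)$ is locally constant.
- **(F4)** If $\mathcal T$ is smooth, $M\in\widehat{\mathcal T}_R$, and $\operatorname{RHom}(G_R,M)$ is perfect over $R$ for all $G\in\mathcal T$, then $M\in\mathcal T_R$.

From now on $\mathcal T$ is proper. *Numerical* means that $v(E)$ depends only on $\chi(-,E)$. We use only the consequence that $v(E_s)$ is constant on the $k$-points of a connected finite type base.

The *mass* $m(E)$ is the sum of $|Z|$ over the HN factors of $E$. The largest and smallest HN phases are $\phi^\pm(E)$, with $\phi^\pm(0)=\mp\infty$. We need three facts about $\sigma$.

- **(S1)** Semistable objects of bounded mass have finitely many classes. This follows from the support property.
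- **(S2)** For a triangle $E'\to E\to E''$, one has $m(E)\le m(E')+m(E'')$ [I, Proposition 3.3].
- **(S3)** Small deformations of $Z$ lift to small deformations of $\sigma$ [B]. If $Z(\Lambda)\subset\mathbb Q+i\mathbb Q$, the heart $\mathcal P((0,1])$ is noetherian [AP, Proposition 5.0.1].

Apply (S3) to a rotation of $\sigma$. For any $\alpha<\beta$, we get a bounded t-structure with noetherian heart such that
$$\mathcal T^{\le0}\subset\mathcal P(>\alpha),\qquad \mathcal T^{\ge1}\subset\mathcal P(<\beta).\tag{2.1}$$
The same applies to $\mathcal T^{op}$, with central charge $\overline Z$ and slicing $\mathcal P^{op}(\phi)=\mathcal P(-\phi)$.

Write $\langle-\rangle$ for closure under extensions and direct summands, without shifts. For a field $L\supset k$, put
$$\mathcal U_L(\alpha)=\langle F_L:F\in\mathcal P(>\alpha)\rangle,\qquad 
\mathcal V_L(\beta)=\langle F_L:F\in\mathcal P(<\beta)\rangle .$$

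If $L/k$ is finitely generated, any $E\in\mathcal T_L$ spreads out over an affine variety with function field $L$. Its *general fibres* are its fibres at the $k$-points of a sufficiently small dense open subset. Facts (F1) and (F3) give:

- **(G1)** Objects of $\mathcal U_L(\alpha)$ have general fibres in $\mathcal P(>\alpha)$. Objects of $\mathcal V_L(\beta)$ have general fibres in $\mathcal P(<\beta)$.
- **(G2)** If $\operatorname{Hom}(E_s,F_s)=0$ at one point of such a variety, then $\operatorname{Hom}(E,F)=0$ over $L$. In particular, an object with zero general fibres is zero.

**Lemma 2.1.** *Let $E'\to E\to E''$ be a triangle in an idempotent complete triangulated category, with $\operatorname{Hom}(E',E'')=\operatorname{Hom}(E',E''[-1])=0$. Every summand $E_1$ of $E$ lies in a triangle $E_1'\to E_1\to E_1''$ whose outer terms are summands of $E'$ and $E''$.*

*Proof.* By the two vanishings, an idempotent of $E$ extends uniquely to an endomorphism of the triangle. By uniqueness the extension is idempotent. A direct summand of an exact triangle is exact. ∎

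## 3. The large heart over a polynomial ring

Let $\mathcal C$ be a category, not necessarily proper, with a bounded t-structure whose heart $\mathcal A$ is noetherian. The t-structure extends to $\widehat{\mathcal C}$, with truncations commuting with filtered colimits [AGH, §2]. The extended heart is the Grothendieck category $\operatorname{Ind}\mathcal A$, whose noetherian objects are those of $\mathcal A$.

Since $R\otimes_k-$ is t-exact, $\widehat{\mathcal C}_R$ has a t-structure detected by the forgetful functor to $\widehat{\mathcal C}$. Its heart consists of the $R$-modules in $\operatorname{Ind}\mathcal A$. Call such a module *finitely generated* if it is a quotient of $F_R$ for some $F\in\mathcal A$.

**Proposition 3.1.** *For $R=k[t]$, this t-structure restricts to a bounded t-structure on $\mathcal C_{k[t]}$. The restricted heart is noetherian and consists of the finitely generated modules. The restricted aisle is $\langle F_{k[t]}:F\in\mathcal C^{\le0}\rangle$. If $M\in\mathcal C_{k[t]}^{\ge1}$, then $M_a\in\mathcal C^{\ge1}$ for all but finitely many $a\in k$.*

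*Proof.* For $F\in\mathcal A$, the module $F\otimes k[t]$ is noetherian by Hilbert's argument. Indeed, a submodule $N$ has subobjects $\ell_n(N)\subset F$ of leading coefficients in degree $n$. These increase with $n$ and with $N$, and they detect strict inclusions of submodules. Since $F$ is noetherian, ascending chains of submodules stabilize.

So the finitely generated modules form a noetherian Serre subcategory. The bounded objects with finitely generated cohomology therefore form a thick subcategory, which contains $\mathcal C_{k[t]}$.

Conversely, let $M$ be generated by a subobject $F_0\in\mathcal A$, and put $F_n=\sum_{j\le n}t^jF_0\in\mathcal A$. The maps
$$t\colon F_n/F_{n-1}\longrightarrow F_{n+1}/F_n$$
are epimorphisms. By noetherianity they are isomorphisms for all $n\ge N$, for some $N\ge1$. We claim that
$$0\to F_{N-1}\otimes k[t]\xrightarrow{\ \iota\otimes t-t_M\otimes1\ }F_N\otimes k[t]\to M\to0\tag{3.1}$$
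is exact, where $\iota$ is the inclusion. This complex is the union, over $j\ge0$, of the complexes
$$0\to F_{N-1}\otimes k[t]_{<j}\to F_N\otimes k[t]_{\le j}\to F_{N+j}\to0.$$
The one for $j=0$ is exact. The successive quotients are
$$0\to F_{N-1}\to F_N\xrightarrow{t^j}F_{N+j}/F_{N+j-1}\to0,$$
which are exact by the choice of $N$. This proves the claim.

By (3.1), $M$ is compact and lies in $\langle F_{k[t]}:F\in\mathcal C^{\le0}\rangle$. This gives all assertions but the last.

For $M$ in the restricted heart, $M_a$ is the cone of $t-a$ on $M$. The submodules $\ker(t-a)$ for distinct $a$ form a direct sum inside the noetherian module $M$. So almost all of them vanish, and $M_a\in\mathcal A$ for almost all $a$. Apply this to the finitely many cohomology objects of an object of $\mathcal C^{\ge1}_{k[t]}$. ∎

Define *large* subsets of $k^n$ inductively. The only large subset of $k^0$ is $k^0$. A subset $Y\subset k^n$ is large if $\{a':(a',a_n)\in Y\}$ is large in $k^{n-1}$ for all but finitely many $a_n$. By induction, large sets are nonempty, finite intersections of large sets are large, and nonempty Zariski open sets are large.

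**Corollary 3.2.** *Let $K=k(t_1,\dots,t_n)$, $E\in\mathcal T_K$ and $\alpha<\beta$.*

1. *There is a triangle $E'\to E\to E''$ with $E'\in\mathcal U_K(\alpha)$ and with $E''_a\in\mathcal P(<\beta)$ for a large set of $a$.*
2. *There is a triangle $E'\to E\to E''$ with $E''\in\mathcal V_K(\beta)$ and with $E'_a\in\mathcal P(>\alpha)$ for a large set of $a$.*

*Proof.* Choose a t-structure as in (2.1), and put $R=k[t_1,\dots,t_n]$. Applying Proposition 3.1 $n$ times gives a t-structure on $\mathcal T_R$ with aisle $\langle F_R:F\in\mathcal T^{\le0}\rangle$. Specializing one variable at a time shows that any object of $\mathcal T_R^{\ge1}$ has its fibres in $\mathcal T^{\ge1}$ on a large set.

By clearing denominators, the objects $M_K$ with $M\in\mathcal T_R$ form a triangulated subcategory of $\mathcal T_K$. It contains the generators, so $E$ is a summand of some $M_K$. Apply Lemma 2.1 to
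$$(\tau^{\le0}M)_K\to M_K\to(\tau^{\ge1}M)_K.$$
Its hypotheses hold because Hom commutes with localization. The resulting splittings spread out over an open set, which proves (1). By (F2), statement (2) is statement (1) for $\mathcal T^{op}$. ∎

## 4. Controlling both truncations

**Proposition 4.1.** *Let $K=k(t_1,\dots,t_n)$ and $\alpha<\beta$. Every $E\in\mathcal T_K$ lies in a triangle*
$$E'\to E\to E'',\qquad E'\in\mathcal U_K(\alpha),\quad E''\in\mathcal V_K(\beta).$$

*Proof.* Choose $\gamma\in(\alpha,\beta)$. Corollary 3.2(1) gives a triangle $E'\to E\to E''$ with $E'\in\mathcal U_K(\alpha)$ and $E''_a\in\mathcal P(<\gamma)$ on a large set. Corollary 3.2(2), applied to $E''$, gives a triangle
$$F'\to E''\to F''$$
with $F''\in\mathcal V_K(\beta)$ and $F'_a\in\mathcal P(>\gamma)$ on a large set.

The two large sets have a common point $a$ in an open set over which both $F'$ and $E''$ are defined. There $\operatorname{Hom}(F'_a,E''_a)=0$. By (G2), the map $F'\to E''$ is zero. So $E''$ is a summand of $F''$ and lies in $\mathcal V_K(\beta)$. ∎

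For $L/k$ finitely generated, define $\mathcal P_L(\phi)$ to consist of the objects whose general fibres lie in $\mathcal P(\phi)$. By (G2), $\operatorname{Hom}(\mathcal P_L(\phi),\mathcal P_L(\psi))=0$ for $\phi>\psi$.

**Proposition 4.2.** *$\mathcal P_L$ is a slicing of $\mathcal T_L$, and*
$$\mathcal P_L(\phi)\subset\mathcal U_L(\alpha)\cap\mathcal V_L(\beta)\qquad\text{whenever }\alpha<\phi<\beta.\tag{4.1}$$

*Proof.* In Steps 1–3, we take $L=K=k(t_1,\dots,t_n)$. Fix $E\in\mathcal T_K$.

*Step 1: only finitely many HN phases occur among the general fibres.* The object $E$ is built from finitely many constant objects. So its general fibres lie in $\mathcal P([c,d])$ for some $c<d$.

Let $\alpha<\beta$ trisect $[c,d]$, and take the triangle of Proposition 4.1. Use (G1) and the rotated triangles $E''[-1]\to E'\to E$ and $E\to E''\to E'[1]$. They show that the general fibres of $E'$ lie in $\mathcal P([\alpha,d])$ and those of $E''$ lie in $\mathcal P([c,\beta])$. Both intervals have length $\frac23(d-c)$.

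Repeating this, we write $E$ as an iterated extension of finitely many objects $F$, each with general fibres in $\mathcal P(J)$ for an interval $J$ of length at most $\frac12$. For such an object, $m(F_s)\le\sqrt2\,|Z(F_s)|$, and the right side is independent of $s$. By (S2), the general fibres of $E$ have bounded mass. By (S1), their HN factors have finitely many classes. Their phases lie in $[c,d]$, so they belong to a finite set $\{\phi_1>\dots>\phi_r\}$.

*Step 2: $E$ has an HN filtration.* We induct on $r$, the case $r\le1$ being trivial. Choose $\phi_2<\alpha<\beta<\phi_1$ with $\beta-\alpha<1$, and take the triangle of Proposition 4.1. For general $s$, compare its fibre with the HN triangle
$$A\to E_s\to B,\qquad A\in\mathcal P(\phi_1),\quad B\in\mathcal P(\le\phi_2).$$

We have $\operatorname{Hom}(A,E''_s)=0=\operatorname{Hom}(E'_s,B)$. So there are maps $A\to E'_s$ and $E'_s\to A$ over $E_s$. We also have $\operatorname{Hom}(A,B[-1])=0$, and $\operatorname{Hom}(E'_s,E''_s[-1])=0$ because $\beta-1<\alpha$. So both composites are identities.

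Thus $E'_s\cong A$ and $E''_s\cong B$. Hence $E'\in\mathcal P_K(\phi_1)$, and the induction hypothesis applies to $E''$.

*Step 3: (4.1) holds over $K$.* Let $E\in\mathcal P_K(\phi)$, and apply Proposition 4.1 to the pair $\phi<\beta$. By (G1) and (G2), the map $E'\to E$ is zero. So $E$ is a summand of $E''\in\mathcal V_K(\beta)$. In the same way, the pair $\alpha<\phi$ gives $E\in\mathcal U_K(\alpha)$.

*Step 4: general $L$.* Since $k$ is perfect, $L$ is finite and separable over some $K=k(t_1,\dots,t_n)$. Let $E\in\mathcal T_L$, and let $G\in\mathcal T_K$ be its restriction of scalars. As $L$ is a direct factor of $L\otimes_KL$, the object $E$ is a summand of $G_L$.

Let $G_j\in\mathcal P_K(\phi_j)$ be the HN factors of $G$. Then $(G_j)_L\in\mathcal P_L(\phi_j)$. Repeated use of Lemma 2.1 gives a filtration of $E$ whose factors are summands of the $(G_j)_L$. This is an HN filtration. If $E\in\mathcal P_L(\phi)$, only the factor of phase $\phi$ can be nonzero, so (4.1) follows from Step 3. ∎

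## 5. Proof of Theorem A

**(1)** The slicings of Proposition 4.2 are compatible with extensions of finitely generated fields. For arbitrary $L$, let $\mathcal P_L(\phi)$ consist of the base changes of objects of $\mathcal P_{L_0}(\phi)$, where $L_0\subset L$ is finitely generated over $k$. By (F1) and (F3) this is a slicing, and (4.1) still holds. The class of an object over $L$ is defined as the class of the general fibres of a model over some $L_0$.

Let $\mathcal P'$ be another slicing with $\mathcal P(\phi)_L\subset\mathcal P'(\phi)$ for all $\phi$. By (4.1), $\mathcal P_L(\phi)\subset\mathcal P'((\alpha,\beta))$ whenever $\alpha<\phi<\beta$. So $\mathcal P_L(\phi)\subset\mathcal P'(\phi)$ for all $\phi$, and uniqueness of HN filtrations forces equality.

For $E\in\mathcal T_L$, we claim that
$$\begin{aligned}
\phi^+(E)&=\sup\{\psi:\operatorname{Hom}(A_L,E)\ne0\text{ for some }A\in\mathcal P(\psi)\},\\
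\phi^-(E)&=\inf\{\psi:\operatorname{Hom}(E,B_L)\ne0\text{ for some }B\in\mathcal P(\psi)\}.
\end{aligned}\tag{5.1}$$
The supremum is clearly at most $\phi^+(E)$. If it is at most $\alpha$, then $\operatorname{Hom}(\mathcal U_L(\alpha),E)=0$, and (4.1) gives $\phi^+(E)\le\alpha$. The second formula is dual. The criterion in (1) follows.

**(2)** Over an integral base, spread out the HN filtration of the generic fibre. After shrinking the base, each factor has all its closed fibres in the corresponding $\mathcal P(\phi_j)$. They are nonzero, because their class is constant. By the definition of $\mathcal P_{\kappa(x)}$, the filtration induces the HN filtration at every point $x$. Noetherian induction gives the stratification.

**(3)** We may assume $S$ is affine. By (F1) and the invariance of $\phi^\pm$ under field extension, we may also assume it has finite type. By (2), the set in question is constructible.

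For fixed $A,B\in\mathcal T$, the conditions $\operatorname{Hom}(A_{\kappa(x)},E_x)\ne0$ and $\operatorname{Hom}(E_x,B_{\kappa(x)})\ne0$ are closed. So by (5.1), $\phi^+$ can only increase under specialization, and $\phi^-$ can only decrease. Our constructible set is therefore stable under generization, hence open.

**(4)** For smooth and proper $\mathcal T$, the objects without negative self-extensions form an algebraic stack locally of finite type over $k$ ([TV, Theorem 3.6 and §3.4]; see [L] for $D^b(X)$). Semistable objects have no negative self-extensions, and the class is locally constant in families. By (3), $\mathcal M_\sigma(w,\phi)$ is an open substack. ∎

## 6. Proof of Theorem B

Write $\mathcal M=\mathcal M_\sigma(w,\phi)$. Its $k$-points have only scalar endomorphisms, and by semicontinuity so do all its points. Hence $\mathcal M$ is a $\mathbb G_m$-gerbe over an algebraic space $M$ locally of finite type ([TV, §3.4], [L]).

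For two families $E,F$ in $\mathcal M$ over a noetherian affine base, $\operatorname{RHom}(E,F)$ is represented by finite projective modules in nonnegative degrees. So $\operatorname{Isom}(E,F)$ is open in an affine scheme of finite type over the base. Thus $M$ is quasi-separated.

**Separatedness.** Over any field, a nonzero map between objects of $\mathcal M$ is an isomorphism. Indeed, after descending to a finitely generated field, its general fibres are nonzero maps between stable objects of the same phase. So its cone vanishes by (G2).

Let $E,F$ be generically isomorphic families over a discrete valuation ring with residue field $\kappa$. Then $\operatorname{Hom}(E,F)$ is a nonzero finite module, and $\operatorname{Hom}(E,F)\otimes\kappa$ injects into $\operatorname{Hom}(E_\kappa,F_\kappa)$. So some map $E\to F$ is nonzero on the closed fibre, and is therefore an isomorphism there. Nakayama's lemma, applied to the endomorphisms of its cone, shows that it is an isomorphism. Maps to $M$ lift to $\mathcal M$ after extending the valuation ring, so the valuative criterion shows that $M$ is separated.

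**A gap in the phases.** Rotate and rescale so that $\phi=\frac12$ and $Z(w)=i$. By (S1), there is $\varepsilon\in(0,\frac14)$ such that no semistable object of mass at most $\sqrt2$ has phase $\psi$ with $0<|\psi-\frac12|<\varepsilon$. Then
$$F\in\mathcal P\big((\tfrac12-\varepsilon,\tfrac12+\varepsilon)\big)\ \text{ and }\ \operatorname{Im}Z(F)\le1\quad\Longrightarrow\quad F\in\mathcal P(\tfrac12),\tag{6.1}$$
because each HN factor of such an $F$ has mass at most $\sqrt2$.

**Irreducible components are quasi-compact.** Let $Y$ be an irreducible component of $M$. Apply (5.1) to an object representing its generic point, and then use semicontinuity. This gives two fixed objects
$$A\in\mathcal P\big((\tfrac12-\varepsilon,\tfrac12]\big),\qquad B\in\mathcal P\big([\tfrac12,\tfrac12+\varepsilon)\big)$$
such that every $F\in Y(k)$ admits nonzero maps $A\to F$ and $F\to B$.

Take images in the heart $\mathcal P((0,1])$. The image of $A\to F$ is a quotient of $A$ and a subobject of $F$. So it satisfies the hypotheses of (6.1) and lies in $\mathcal P(\frac12)$. Since $F$ is stable, $A\to F$ is surjective. The same argument shows that $F\to B$ is injective. Thus every $F\in Y(k)$ is the image of some $f\in\operatorname{Hom}(A,B)$.

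Over the affine space $\operatorname{Hom}(A,B)$, consider the family $D=\operatorname{cone}(f)[-1]$. On each stratum given by Theorem A(2), let $D'\to D$ be the part of the filtration with positive phases. Its fibre at $f$ is $\ker f$. So the cone of $D'\to D\to A$ is a family with fibres $\operatorname{im}f$.

Restrict these finitely many families to the open loci where they lie in $\mathcal M$. We obtain a finite type scheme whose image in $M$ contains $Y(k)$. This image lies in a quasi-compact open subspace $W\subset M$. The closed set $Y\setminus W$ has no $k$-points, so it is empty. Hence $Y$ has finite type.

**Reduction to a rational central charge.** By (S3), choose $\sigma'=(Z',\mathcal P')$ with $Z'(\Lambda)\subset\mathbb Q+i\mathbb Q$, with $Z'(w)=i$, and with slicing at distance less than $\varepsilon/2$ from $\mathcal P$.

By (6.1), an object of $\mathcal P'(\frac12)$ of class $w$ lies in $\mathcal P(\frac12)$. Conversely, let $F\in\mathcal P(\frac12)$ have class $w$. Its $\sigma'$-HN factors satisfy the hypotheses of (6.1), so they lie in $\mathcal P(\frac12)$. Since $F$ is stable, there is only one factor, and $F\in\mathcal P'(\frac12)$.

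So replacing $\sigma$ by $\sigma'$ does not change $\mathcal M$. After multiplying the central charge by $i$, we may assume that $\phi=1$ and that $\mathcal A=\mathcal P((0,1])$ is noetherian.

**Properness.** We follow the extension argument of [AP, §4]. Let $\operatorname{Spec}R$ be a smooth connected affine curve with function field $L$, and let $E\in\mathcal M(L)$. We show that $E$ extends over $R$.

Use the t-structure on $\widehat{\mathcal T}_R$ from §3. We have $E\in\mathcal U_L(0)$ and $\operatorname{Hom}(F_L,E)=0$ for $F\in\mathcal P(>1)$. So $E$, viewed in $\widehat{\mathcal T}_R$, lies in the heart. It is the directed union of its finitely generated $R$-submodules. Since $E$ is compact over $L$, one such submodule $N$ satisfies $N_L=E$.

The ring $R$ is finite over a subring $k[t]$, so $N\in\mathcal T_{k[t]}$ by Proposition 3.1. For $G\in\mathcal T$, the complex $\operatorname{RHom}(G_R,N)$ therefore has bounded, finitely generated cohomology. It is perfect because $R$ is regular. By (F4), $N\in\mathcal T_R$.

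At a closed point $c$, a uniformizer acts injectively on the localization of $N\subset E$. Hence the fibre $N_c$ lies in $\mathcal A$. It has class $w$, and $\operatorname{Im}Z(w)=0$, so $N_c\in\mathcal P(1)$. Thus $N\in\mathcal M(R)$ extends $E$.

By Tsen's theorem, every $L$-point of $Y$ lifts to $\mathcal M$. So every rational map from a smooth curve to $Y$ extends. Since $Y$ is separated and of finite type, Chow's lemma shows that it is proper. ∎

## 7. Proof of Theorem C

We apply the usual tilting construction on surfaces [B2, AB] to a divisor that is not ample.

Let $C$ be a smooth complex projective curve of genus $g\ge2$. By Mumford's example [H, Chapter I, §10], there is a rank two bundle $V$ of degree zero on $C$ such that, on $X=\mathbb P(V)$, the class $H=c_1(\mathcal O(1))$ satisfies
$$H^2=0,\qquad H\cdot\Gamma>0\ \text{ for every curve }\Gamma\subset X.$$
Let $f$ be the class of a fibre. Then $\operatorname{NS}(X)=\mathbb ZH\oplus\mathbb Zf$, with $f^2=0$ and $H\cdot f=1$. This lattice is even, so $\operatorname{ch}_2$ takes integer values. Put
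$$Z(E)=\operatorname{ch}_0(E)-\operatorname{ch}_2(E)+i\,H\cdot\operatorname{ch}_1(E).$$
Take $\Lambda=\mathbb Z[i]$ and $v=Z$. This map is numerical. It is surjective because $Z(\mathcal O)=1$ and $Z(\mathcal O(f))=1+i$.

Since $H$ is nef, torsion-free sheaves have HN filtrations for the slope $\mu_H=H\cdot c_1/\operatorname{rk}$ (see [GKP]). Let $\mathsf T$ consist of the sheaves whose torsion-free part has all HN slopes positive. Let $\mathsf F$ consist of the torsion-free sheaves with all HN slopes at most zero. This is a torsion pair, and $\mathcal A=\langle\mathsf F[1],\mathsf T\rangle$ is the heart of a bounded t-structure. Below, $\mathcal H^j$ denotes ordinary cohomology sheaves.

**Lemma 7.1.** *Let $0\neq E\in\mathcal A$. Then $\operatorname{Im}Z(E)\ge0$. If equality holds, then $\mathcal H^0(E)$ has finite length and $Z(E)<0$.*

*Proof.* The inequality holds by construction. Suppose it is an equality. Then $H\cdot c_1$ vanishes on both $\mathcal H^0(E)\in\mathsf T$ and $F=\mathcal H^{-1}(E)\in\mathsf F$. So $\mathcal H^0(E)$ is torsion. It has finite length because $H$ is positive on every curve.

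The sheaf $F$ is zero or $\mu_H$-semistable of slope zero. So it has a filtration whose factors $G$ are torsion-free and $\mu_H$-stable of slope zero. Fix an ample class $D$. Nonzero subsheaves of $G$ of smaller rank have $\mu_H\le-1/\operatorname{rk}G$, and their $D$-slopes are bounded above. Hence $G$ is slope stable for the ample class $H+\delta D$, for small rational $\delta>0$. Bogomolov's inequality gives
$$2\operatorname{rk}(G)\operatorname{ch}_2(G)\le c_1(G)^2.$$
Since $H\cdot c_1(G)=0$, the class $c_1(G)$ is a multiple of $H$, and the right side is zero. So $\operatorname{ch}_2(F)\le0$, and
$$Z(E)=-\operatorname{length}\mathcal H^0(E)-\operatorname{rk}F+\operatorname{ch}_2(F)<0.\qquad∎$$

**Lemma 7.2.** *The category $\mathcal A$ is noetherian.*

*Proof.* Let $K_1\subset K_2\subset\cdots\subset E$ in $\mathcal A$. The integers $\operatorname{Im}Z(K_j)$ are nondecreasing and bounded. After discarding initial terms and dividing by one $K_j$, we may assume that they are all zero.

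The subsheaves $\mathcal H^{-1}(K_j)\subset\mathcal H^{-1}(E)$ stabilize, say to $F$. Discard further terms and divide by $F[1]$. By Lemma 7.1, each $K_j$ is now a sheaf of finite length. There is an exact sequence of sheaves
$$0\to\mathcal H^{-1}(E)\to\mathcal H^{-1}(E/K_j)\to K_j\to\mathcal H^0(E).$$
The second sheaf is torsion-free and agrees with the first outside a finite set. So it embeds in $\mathcal H^{-1}(E)^{\vee\vee}$. The image of $K_j$ lies in the maximal finite length subsheaf of $\mathcal H^0(E)$. These two facts bound the length of $K_j$ independently of $j$, so the chain stabilizes. ∎

A stability function on a noetherian heart has HN filtrations if its imaginary part has discrete image [MS, Proposition 4.10]. So $(Z,\mathcal A)$ defines a stability condition $\sigma$. The support property holds trivially, since $|v(E)|=|Z(E)|$.

Take $w=-1$. On nonzero objects of $\mathcal P(1)$, the additive function $-Z$ takes positive integer values. So every object of $\mathcal P(1)$ of class $w$ is stable.

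For $n\in\mathbb Z$, put
$$E_n=\mathcal O_X(nH)[1].$$
Since $H^2=0$, we have $E_n\in\mathcal A$ and $Z(E_n)=-1$. Thus every $E_n$ is stable of phase $1$, class $w$ and mass $1$.

The Chern characters $\operatorname{ch}(E_n)=(-1,-nH,0)$ are distinct, and the Chern character is locally constant in families. So $\mathcal M_\sigma(w,1)$ has infinitely many connected components. A good moduli space morphism is quasi-compact, so this stack has no proper good moduli space.

For $n\ge0$, Riemann–Roch on $C$ gives
$$\dim\operatorname{Hom}(\mathcal O_X,E_n)=h^1(C,\operatorname{Sym}^nV)\ge(n+1)(g-1).$$
This proves (1).

Finally, the objects $E_n\oplus E_{-n}$ are semistable of phase $1$, and all have Chern character $(-2,0,0)$. The function $\dim\operatorname{Hom}(\mathcal O_X,-)$ is unbounded on them. So they cannot all occur in one family over a finite type base. This proves (2). ∎
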